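# Rigidity of hyperholomorphic bundles on higher-dimensional hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an irreducible compact hyperkähler manifold of dimension $2n\ge4$. We prove that every hyperholomorphic bundle $V$ on $X$ satisfies $h^1(X,V)\le\kappa_n\operatorname{rk}V$, with an explicit constant depending only on $n$. Hence, unlike on K3 surfaces, the dimension of a moduli space of stable hyperholomorphic bundles is bounded in terms of the rank and $n$. We compute $H^1(X,S^kT_X)$ for all $k$, and deduce that $T_X$ is infinitesimally rigid exactly when $b_3(X)=0$. We prove the positivity of $\mathrm{ch}_4$ conjectured by Sawon and by Beckmann–Song. We show that $b_3<4n^2$, and that $b_3\neq0$ forces $b_2<4\log_2n+6$. Finally, we strengthen a theorem of Biswas and Tomberg on irreducible bundles over the twistor space of $X$.

## 1. Introduction

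Throughout, $X$ is a compact simply connected hyperkähler manifold with holonomy $\mathrm{Sp}(n)$. We fix one of its complex structures, so $\dim_{\mathbb C}X=2n$.

A Hermitian holomorphic bundle is *hyperholomorphic* if its curvature is $\mathrm{SU}(2)$-invariant, that is, of type $(1,1)$ for all the complex structures. Such a bundle extends to the twistor space $\pi:\mathrm{Tw}(X)\to\mathbb P^1$. By Verbitsky [Ve], a stable bundle with $\mathrm{SU}(2)$-invariant $c_1$ and $c_2$ is hyperholomorphic. On all but countably many fibres of $\pi$, this covers every stable bundle.

A stable bundle $E$ is *projectively hyperholomorphic* if its Hermite–Einstein metric makes $\operatorname{End}E$ hyperholomorphic. See [OG2] for a survey.

### The size of the moduli spaces

Biswas and Tomberg [BT] construct irreducible bundles on the twistor space of a K3 surface from positive-dimensional moduli spaces of hyperholomorphic bundles. On a K3 surface these spaces have arbitrarily large dimension in every rank $r\ge2$, by Riemann–Roch.

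For $n\ge2$, Riemann–Roch does not determine the dimension. The moduli spaces are known to have quadratic singularities [Ve, MO], and their dimension can be arbitrarily large if the rank is allowed to grow [OG1]. To my knowledge, no upper bound independent of the Chern classes was known.

**Theorem A.** *Let $n\ge2$. Put $\kappa_2=187$, $\kappa_3=58$, and $\kappa_n=4n(n+1)$ for $n\ge4$. Every hyperholomorphic bundle $V$ on $X$ satisfies*
$$h^1(X,V)\le\kappa_n\operatorname{rk}V.$$
*In particular, $\dim\operatorname{Ext}^1(E,E)\le\kappa_n(r^2-1)$ for every stable projectively hyperholomorphic bundle $E$ of rank $r$.*

### The tangent bundle

The deformations of $T_X$ were considered by Charles [Ch] in connection with the Lefschetz standard conjecture. Gavran [Ga] proved that $T_X$ is rigid for $K3^{[2]}$-type. Bottini [Bo] proved that it is obstructed for generalized Kummer fourfolds, and records the expectation that it is rigid for $K3^{[n]}$-type for all $n$.

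**Theorem B.** *Let $n\ge2$. Then $H^1(X,S^kT_X)=0$ for all $k\ne1,3$, and $H^1(X,S^3T_X)$ is the line spanned by the Atiyah class. Consequently*
$$\operatorname{Ext}^1(T_X,T_X)\cong H^{2,1}(X).$$

Thus $T_X$ is infinitesimally rigid for the types $K3^{[n]}$, OG6 and OG10, which have $b_3=0$. For generalized Kummer type, $\operatorname{Ext}^1(T_X,T_X)$ has dimension $4$.

### Chern numbers and Betti numbers

Sawon [Sa] conjectured that the Rozansky–Witten invariant $b_{\Theta^{n-2}\Theta_2}(X)$ is negative. This is equivalent to the positivity of the Fujiki constant of $\mathrm{ch}_4=(c_2^2-2c_4)/12$, which Beckmann and Song [BS] also predicted. It was known for $n=2$ and for the known examples. It is the hypothesis in the conditional bounds for $b_2$ in both papers.

**Theorem C.** *Let $n\ge2$ and let $\omega$ be the Kähler class.*

1. *We have*
$$\int_X(c_2^2-2c_4)\,\omega^{2n-4}\ \ge\ \frac5{2n^2+7n+1}\int_Xc_2^2\,\omega^{2n-4}\ >\ 0.$$
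*The first inequality is an equality for $K3^{[2]}$-type.*
2. *We have $b_2\le2n^2+5n+5$ and $b_3<4n^2$.*
3. *If $b_3\ne0$, then $b_2<4\log_2n+6$. If moreover $n=3$, then $b_2\le8$.*

The previous results on Betti numbers are as follows.

- For $n=2$, Guan [Gu] proved $b_2\le23$. Classification results have since been announced in this dimension (see [FWZ2]), and I claim no novelty for (2) and (3) when $n=2$.
- For $n=3$, Fu, Wang, Wang and Zheng [FWWZ] proved that $b_2\le23$, and that $b_3\ne0$ implies $b_2\le18$.
- For $n\ge5$, Fu, Wang and Zheng [FWZ1] obtained $b_2\le8n+13$, using recent preprints on the SYZ conjecture and on bases of Lagrangian fibrations.
- The SYZ theorem also gives finiteness of deformation types with $b_2\ge5$ in each dimension [EM], hence non-explicit bounds for their Betti numbers.

For $n\ge3$, the bound for $b_2$ in (2) is weaker than those of [FWWZ, FWZ1], although its proof is elementary. The explicit bound for $b_3$ in all dimensions and the logarithmic bound in (3) appear to be new. Sawon also conjectured signs for the graphs $\Theta_k$ with $k\ge3$. We do not address these.

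### Small rank and the twistor space

A bundle on $\mathrm{Tw}(X)$ is *irreducible* if it has no nonzero subsheaf of smaller rank. Tomberg asked whether such a bundle must be stable on the general fibre of $\pi$. Biswas and Tomberg [BT] proved this in prime rank, and disproved it in every composite rank for K3 surfaces.

**Theorem D.** *Let $n\ge1$.*

1. *Let $E$ be a stable projectively hyperholomorphic bundle of rank at most $n$. Then $x^2\ne0$ for every nonzero $x\in\operatorname{Ext}^1(E,E)$. Hence $E$ is an isolated point of its moduli space.*
2. *Let $\mathcal E$ be an irreducible bundle of rank $r$ on $\mathrm{Tw}(X)$. If $r$ has no divisor $k$ with $n<k<r$, then $\mathcal E$ is stable on all but finitely many fibres of $\pi$. This applies to every $r\le2n+1$.*

For $n=1$, part (2) is the prime rank theorem of [BT].

### Method

We use Verbitsky's Hodge theory for hyperholomorphic bundles [Ve] and the calculus of Atiyah classes from Rozansky–Witten theory [Ka, HS]. A product of four classes of degree one can be split into two pairs in several ways. When $n\ge2$, a Hodge index theorem in degree two controls each splitting, and we compare the results. This strategy is modelled on the bootstrap method in physics; see [BH] for a Riemannian version.

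In Sections 2–6 we assume $n\ge2$.

## 2. A Hodge index theorem with coefficients

Let $\Omega\cong T_X$ be the holomorphic cotangent bundle. We use local unitary frames $e_1,\dots,e_{2n}$ of $\Omega$ in which the symplectic form is
$$\sigma=\tfrac12\epsilon_{ab}\,e_a\wedge e_b=e_1\wedge e_2+\dots+e_{2n-1}\wedge e_{2n}.$$
Repeated indices are summed, and capital letters in subscripts are multi-indices. Put $t=[\bar\sigma]$, so that $H^*(X,\mathcal O)=\mathbb C[t]/(t^{n+1})$.

The bundle $\Omega$ is hyperholomorphic. Hyperholomorphic bundles are closed under duals, tensor products and parallel subbundles, and their holomorphic sections are parallel. Each is an orthogonal sum of stable ones. The stable ones are those with irreducible holonomy representation.

Let $j$ be the antilinear algebra automorphism of $\Lambda^{0,*}$ with $j\bar e_a=\epsilon_{ab}\bar e_b$. It is parallel and fixes $\bar\sigma$, and $j^2=(-1)^q$ in degree $q$. For a $\operatorname{Hom}(V,W)$-valued form put
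$$(f\otimes\alpha)^\dagger=f^*\otimes j\alpha,$$
where $f^*$ is the Hermitian adjoint. We regard $V$ as $\operatorname{Hom}(\mathcal O,V)$. For $\phi,\chi$ of degrees $p,q$,
$$\phi^{\dagger\dagger}=(-1)^p\phi,\qquad(\phi\chi)^\dagger=(-1)^{pq}\chi^\dagger\phi^\dagger,\qquad\operatorname{tr}(\phi\chi)=(-1)^{pq}\operatorname{tr}(\chi\phi).\tag{2.1}$$

For hyperholomorphic coefficients, the Dolbeault Laplacian $\Delta$ commutes with $\dagger$, with $\bar\sigma\wedge{}$, and with the adjoint of $\bar\sigma\wedge{}$. This is due to Verbitsky [Ve], and we recall the reason. The bundle $\Lambda^{0,*}$ is the spinor bundle, and the Lichnerowicz formula reads $2\Delta=\nabla^*\nabla+c(F)$. The curvature $F$ lies in $\mathfrak{sp}(n)\otimes_{\mathbb R}\mathfrak u(V)$, and $c(F)$ is a real multiple of its natural action on $\Lambda^{0,*}\otimes V$. The three operators are parallel and equivariant for this action.

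So $\dagger$ commutes with harmonic projection. It therefore acts on cohomology, and (2.1) holds there. The same applies to the algebra $H^*(\operatorname{End}E)$ when $E$ is only projectively hyperholomorphic.

For $P\in H^{2k}(\operatorname{End}V)$ with $k\le n$, define the number $\tau(P)$ by $\operatorname{tr}P=\tau(P)t^k$. For classes of degree $q\le2$ put
$$\langle\phi,\chi\rangle=\tau(\phi\chi^\dagger).$$
In a unitary frame, $\langle\phi,\chi\rangle t^q=\phi_I\,j\chi_I$. Classes with values in orthogonal parallel subbundles are orthogonal.

**Lemma 2.1.** *Let $V$ be hyperholomorphic. The Hermitian form $\langle\ ,\ \rangle$ is positive definite on $H^1(V)$. There is an orthogonal decomposition*
$$H^2(V)=tH^0(V)\oplus H^2(V)_{\rm prim},$$
*preserved by parallel bundle maps. The form is positive definite on the first summand and negative definite on the second.*

*Proof.* For $(0,1)$-forms $\alpha,\beta$ and $(0,2)$-forms $\xi,\eta$ we have the pointwise identities
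$$\alpha\wedge j\beta\wedge\bar\sigma^{n-1}=\frac{(\alpha,\beta)}n\,\bar\sigma^n,\qquad
\xi\wedge j\eta\wedge\bar\sigma^{n-2}=\frac{(\xi,\bar\sigma)\overline{(\eta,\bar\sigma)}-(\xi,\eta)}{n(n-1)}\,\bar\sigma^n.\tag{2.2}$$
They are checked on the orthonormal monomials in the $\bar e_a$. The first gives the claim for $H^1$.

Write a harmonic $V$-valued $(0,2)$-form as $u=\bar\sigma s+u_0$, with $u_0$ pointwise orthogonal to $\bar\sigma\otimes V$. Both $s$ and $u_0$ are harmonic. The second identity gives
$$\langle u,u\rangle=\|s\|^2-\frac{\|u_0\|^2}{n(n-1)},$$
where the norms are mean-square norms over $X$. ∎

In particular, the form is negative definite on $H^2(V)$ if $V$ has no parallel sections.

If $V$ is stable, then $H^0(\operatorname{End}V)=\mathbb C$. So on the real space of self-adjoint classes in $H^2(\operatorname{End}V)$, the form $\tau(PQ)$ is nondegenerate with exactly one positive direction. Hence
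$$\tau(Q^2)>0\ \Longrightarrow\ Q^\perp\text{ is negative definite, and }\ \tau(P^2)\,\tau(Q^2)\le\tau(PQ)^2\ \text{ for all }P.\tag{2.3}$$

If $\phi$ has degree one, then (2.1) shows that $\phi\phi^\dagger$ and $\phi^\dagger\phi$ are self-adjoint and that
$$\tau\big((\phi\phi^\dagger)^2\big)=-\tau\big((\phi^\dagger\phi)^2\big).\tag{2.4}$$

**Lemma 2.2.** *Let $V$ be a stable hyperholomorphic bundle of rank $r$. Suppose that a self-adjoint class $C\in H^2(\operatorname{End}V)$ annihilates an $h$-dimensional subspace of $H^1(V)$. Then*
$$(r+h)\,\tau(C^2)\le\tau(C)^2.$$

*Proof.* An orthonormal basis of the subspace gives a class $\phi\in H^1(\operatorname{Hom}(\mathcal O^h,V))$ with $\phi^\dagger\phi=-t\cdot1$ and $C\phi=0$. The class $P=\phi\phi^\dagger$ satisfies
$$\tau(P)=h,\qquad\tau(P^2)=-h,\qquad CP=0.$$
Put $Q=t\cdot1+P$. Then $\tau(Q^2)=r+h$ and $\tau(CQ)=\tau(C)$. Apply (2.3). ∎

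## 3. The Atiyah class

We raise tensor indices by $v^a=\epsilon_{ba}v_b$. This operation is unitary and commutes with $j$, and $u_av^a=-u^av_a$.

Let $V$ be hyperholomorphic. Write its curvature as $F=e_a\wedge\psi_a$, with $\psi_a=F_{a\bar b}\,\bar e_b$. Then $\psi$ represents the Atiyah class in $H^1(\Omega\otimes\operatorname{End}V)$.

Unitarity gives $F_{a\bar b}^*=F_{b\bar a}$. Invariance under $\mathrm{SU}(2)$ says that $\epsilon_{ca}F_{c\bar b}$ is symmetric in $a,b$. Therefore
$$\psi_a^\dagger=\psi^a,\qquad\psi^a\wedge\bar e_a=0.\tag{3.1}$$
If $\bar\partial x=0$, then $F\wedge x=\bar\partial\nabla^{1,0}x$. So
$$\psi\,x=0\ \text{ in }H^{q+1}(\Omega\otimes V)\qquad\text{for all }x\in H^q(V).\tag{3.2}$$

Define self-adjoint classes $C=C_V\in H^2(\operatorname{End}V)$ and $B=B_V\in H^2(\operatorname{End}\Omega)$ by
$$C=\psi_a\psi^a=-\psi^a\psi_a,\qquad B_{ab}=\operatorname{tr}(\psi_a\psi^b).$$
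We have $\tau(B)=\tau(C)\ge0$. By (2.2), this number is positive unless $V$ is flat.

By (3.2), $C$ annihilates $H^1(V)$. By (3.1), $B$ annihilates the Kähler class, which is a nonzero multiple of $[e_b\otimes\bar e_b]\in H^1(\Omega)$. Applying Lemma 2.2 to $V$ and to $\Omega$ gives, for $V$ stable of rank $r$,
$$\big(r+h^1(V)\big)\,\tau(C^2)\le\tau(C)^2,\tag{3.3}$$
$$(2n+1)\,\tau(B^2)\le\tau(C)^2.\tag{3.4}$$
To bound $h^1(V)$ we therefore need a positive lower bound for $\tau(C^2)$.

Let $\Psi\in H^2(\Omega^{\otimes2}\otimes\operatorname{End}V)$ have components $\Psi_{ab}=\psi_a\psi_b$. By (2.1),
$$\langle\Psi,\Psi\rangle=-\tau(\psi_a\psi_b\psi^b\psi^a)=-\tau(\psi_aC\psi^a)=-\tau(C^2).\tag{3.5}$$

Now take $V=\Omega$. The matrix of $\psi_a$ is $(\psi_a)_{bc}=R_{ab}{}^c$, where $R_{abc}$ is totally symmetric by the symmetries of the hyperkähler curvature tensor [Ka, HS]. Thus the Atiyah class is an element $R\in H^1(S^3\Omega)$. Equation (3.1) gives
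$$j(R_{ab}{}^c)=R^{ab}{}_c,\qquad jR_{abc}=-R^{abc},\tag{3.6}$$
and the definitions give
$$(C_\Omega)_{ab}=(B_\Omega)_{ab}=R_{acd}\,jR_{bcd}.$$
We put
$$\theta=\tau(C_\Omega)=\langle R,R\rangle>0,\qquad\theta_2=\tau(C_\Omega^2).$$

## 4. Symmetric powers: proof of Theorem B

Let $p\ge1$ and $y\in H^1(S^{p+1}\Omega)$. Symmetric powers carry the metric induced from tensor powers. View $y$ as a class $\phi\in H^1(\operatorname{Hom}((S^p\Omega)^*,\Omega))$, and put $P_y=\phi\phi^\dagger$. Thus
$$(P_y)_{ab}=y_{aI}\,jy_{bI},\qquad\tau(P_y)=\langle y,y\rangle,\qquad P_R=C_\Omega.$$

**Lemma 4.1.** *Put $N=2n$, $d=\operatorname{rk}S^p\Omega$ and $\alpha=\dfrac{pN(N+1)}{d(N+p)}$. Then*
$$(1+\alpha)\,\tau(P_y^2)\ \ge\ \frac{(p-1)N}{d(N+p)}\,\langle y,y\rangle^2.$$
*In particular $\tau(P_y^2)\ge0$.*

*Proof.* Define the self-adjoint class $D\in H^2(\operatorname{End}S^p\Omega)$ by $D_{IJ}=y_{aI}\,jy_{aJ}$. It is the transpose of $-\phi^\dagger\phi$. So (2.4) gives $\tau(D^2)=-\tau(P_y^2)$.

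The partial trace $\varpi:\operatorname{End}S^p\Omega\to\operatorname{End}\Omega$ sends $D$ to $P_y$. Its adjoint is $\frac1p\varrho$, where $\varrho$ is the representation of $\mathfrak{gl}_N$ on $S^p\mathbb C^N$. For traceless $M$, the standard formula for the Dynkin index gives
$$|\varrho(M)|^2=\frac{dp(N+p)}{N(N+1)}\,|M|^2.$$
Hence $\varpi\varpi^*=1/\alpha$ on the traceless endomorphisms $\operatorname{End}_0\Omega$.

Consider the orthogonal decomposition
$$\operatorname{End}S^p\Omega=\mathcal O\cdot1\ \oplus\ \varpi^*(\operatorname{End}_0\Omega)\ \oplus\ \ker\varpi.$$
The last summand has no parallel sections, because $S^p\mathbb C^N$ is irreducible under $\mathrm{Sp}(n)$. By Lemma 2.1 it contributes a nonpositive amount to $\tau(D^2)$. Computing the other two contributions gives
$$-\tau(P_y^2)=\tau(D^2)\le\frac{\langle y,y\rangle^2}d+\alpha\Big(\tau(P_y^2)-\frac{\langle y,y\rangle^2}N\Big).$$
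Finally, $\dfrac\alpha N-\dfrac1d=\dfrac{(p-1)N}{d(N+p)}$. ∎

**Corollary 4.2.** *We have $\theta_2>0$. The number $\rho=\theta^2/\theta_2$ satisfies*
$$2n+b_2-2\ \le\ \rho\ \le\ (2n+1)(n+3).\tag{4.1}$$

*Proof.* Lemma 4.1 with $y=R$ and $p=2$ reads
$$\frac{N+6}{N+2}\,\theta_2\ge\frac{2\,\theta^2}{(N+1)(N+2)}.$$
This gives $\theta_2>0$ and the upper bound. The lower bound is (3.3) for $V=\Omega$, since $h^1(\Omega)=b_2-2$. ∎

The inequality $(2n+b_2-2)\theta_2\le\theta^2$ used here was already known [Gu, Sa, BS]. The new point is the lower bound for $\theta_2$.

**Proof of Theorem B.** The case $k=0$ is $H^1(\mathcal O)=0$. Let $y\in H^1(S^{p+1}\Omega)$ with $p\ge1$. If $p=2$, assume also that $\langle y,R\rangle=0$. We must show that $y=0$.

Define $Z\in H^2(S^2\Omega\otimes S^p\Omega)$ by
$$Z_{ab|c_1\dots c_p}=R_{ab}{}^e\,y_{ec_1\dots c_p}.$$
For the bundle $S^{p+1}\Omega$, equation (3.2) says
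$$Z_{ab|c_1\dots c_p}+\sum_{i=1}^pZ_{ac_i|b\,c_1\dots\widehat{c_i}\dots c_p}=0.\tag{4.2}$$

*Step 1: $Z=0$.* If $p=1$, then $Z$ is symmetric in its first two indices and antisymmetric in its last two. So it vanishes.

Let $p\ge2$. For $i=0,1,2$, let $\nu_i$ be the pairing of $Z$ with the tensor obtained by exchanging $i$ indices before the bar with $i$ indices after it. Pair (4.2) first with $Z_{ab|c_1\dots c_p}$ and then with $Z_{bc_1|ac_2\dots c_p}$. This gives
$$\nu_0+p\,\nu_1=0,\qquad2\nu_1+(p-1)\nu_2=0.\tag{4.3}$$

Define $G\in H^2(\Omega\otimes S^{p-1}\Omega)$ by $G_{f|J}=R^{ab}{}_f\,y_{abJ}$. Using (3.6), $j^2=-1$ in degree one, and the anticommutativity of degree-one classes, we find
$$\nu_2t^2=R_{ab}{}^e\,y_{ecdI}\,R^{cd}{}_f\,jy_{fabI}
=-\big(R^{cd}{}_f\,y_{cdeI}\big)\big(R_{ab}{}^e\,jy_{abfI}\big)
=G_{f|eI}\;jG_{e|fI}.$$
Contracting $a$ with $b$ in (4.2) by means of $\epsilon$ gives $\sum_iG_{c_i|c_1\dots\widehat{c_i}\dots c_p}=0$. Pairing this with $G_{c_1|c_2\dots c_p}$ yields $\langle G,G\rangle+(p-1)\nu_2=0$. Together with (4.3), we obtain
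$$2\langle Z,Z\rangle+p\,\langle G,G\rangle=0.\tag{4.4}$$

The class $R\otimes y\in H^2(S^3\Omega\otimes S^{p+1}\Omega)$ is primitive. For $p\ne2$, this is because the bundle has no parallel sections. For $p=2$, the parallel sections form a line, and the corresponding component of $R\otimes y$ is a multiple of $\langle y,R\rangle=0$, by (3.6).

Both $Z$ and $G$ are images of $R\otimes y$ under parallel maps, so both are primitive. Lemma 2.1 and (4.4) force $Z=0$.

*Step 2: $y=0$.* The equation $Z=0$ says that $\psi_a\phi=0$, where $\psi$ is the Atiyah class of $\Omega$. Hence $C_\Omega\phi=0$, and so $\tau(C_\Omega P_y)=0$.

We have $\tau(C_\Omega^2)>0$ by Corollary 4.2, and $\tau(P_y^2)\ge0$ by Lemma 4.1. By (2.3), $P_y=0$. Thus $\langle y,y\rangle=\tau(P_y)=0$, and $y=0$.

The formula for $\operatorname{Ext}^1(T_X,T_X)$ follows from $\operatorname{End}T_X\cong S^2\Omega\oplus\Lambda^2\Omega$. ∎

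## 5. Chern numbers and Betti numbers: proof of Theorem C

For $\gamma\in H^{4,4}(X)$ put
$$\{\gamma\}=n(n-1)\int_X\gamma\,(\sigma\bar\sigma)^{n-2}\Big/\int_X(\sigma\bar\sigma)^n.$$
On $\mathrm{SU}(2)$-invariant classes this is a fixed positive multiple of $\int_X\gamma\,\omega^{2n-4}$, because $\mathrm{SU}(2)$ rotates $\omega$ to a multiple of $\sigma+\bar\sigma$.

For a hyperholomorphic bundle put $\Gamma_{ab}=\psi_a\psi_b+\psi_b\psi_a$. By (2.1) and (3.5),
$$\langle\Gamma,\Gamma\rangle=-2\tau(C^2)-2\tau(\psi_a\psi_b\psi^a\psi^b).$$
We also have $F^2=-e_ae_b\,\psi_a\psi_b$ and
$$e_ae_be_ce_d\,\sigma^{n-2}=\frac{\epsilon_{ab}\epsilon_{cd}-\epsilon_{ac}\epsilon_{bd}+\epsilon_{ad}\epsilon_{bc}}{n(n-1)}\,\sigma^n.$$
Therefore
$$\begin{aligned}
\{(\operatorname{tr}F^2)^2\}&=\tau(C)^2-2\tau(B^2),\\
\{\operatorname{tr}F^4\}&=2\tau(C^2)-\tau(\psi_a\psi_b\psi^a\psi^b)=3\tau(C^2)+\tfrac12\langle\Gamma,\Gamma\rangle.
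\end{aligned}\tag{5.1}$$

Take $V=\Omega$ and put $Z_{ab|cd}=R_{ab}{}^eR_{ecd}$. Then $Z_{ab|cd}=Z_{cd|ab}$ and $(\Psi_{ab})_{cd}=Z_{ac|b}{}^d$. Equation (4.2) holds for $y=R$ as well, and gives $(\Gamma_{ab})_{cd}=-Z_{ab|c}{}^d$. So $\langle\Gamma,\Gamma\rangle=\langle\Psi,\Psi\rangle=-\theta_2$, and (5.1) becomes
$$\{(\operatorname{tr}F_\Omega^2)^2\}=(\rho-2)\theta_2,\qquad\{\operatorname{tr}F_\Omega^4\}=\tfrac52\theta_2.\tag{5.2}$$

**Proof of (1).** By Chern–Weil theory, (5.2) says
$$(8\pi^2)^2\{c_2^2\}=(\rho-2)\theta_2,\qquad(8\pi^2)^2\{c_2^2-2c_4\}=5\theta_2.\tag{5.3}$$
By Corollary 4.2, $\theta_2>0$ and $0<\rho-2\le2n^2+7n+1$. This proves both inequalities. For $K3^{[2]}$-type we have $c_2^2=828$ and $c_4=324$, which gives equality. ∎

In Sawon's notation, $b_{\Theta^{n-2}\Theta_2}=-b_{\Theta^n}/\rho<0$.

We next compute $\tau(C^2)$ for all bundles associated with the frame bundle.

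**Lemma 5.1.** *Let $W$ be associated with a nontrivial representation of $\mathrm{Sp}(n)$. Put*
$$m_2=\sum w_1^2,\qquad m_4=\sum w_1^4,\qquad m_{22}=\sum w_1^2w_2^2,$$
*where the sums run over the weights $w=(w_1,\dots,w_n)$, with multiplicity. Then*
$$\frac{\tau(B_W^2)}{\tau(C_W)^2}=\frac1\rho,\qquad
\frac{\tau(C_W^2)}{\tau(C_W)^2}=\frac{5m_4+m_2+3(\rho-7)m_{22}}{3\rho\,m_2^2}.$$

*Proof.* The weights are invariant under permutations and sign changes. Hence, for $\xi\in\mathfrak{sp}(n)_{\mathbb C}$,
$$\operatorname{tr}_W\xi^2=\frac{m_2}2\operatorname{tr}\xi^2,\qquad
\operatorname{tr}_W\xi^4=\frac{m_4-3m_{22}}2\operatorname{tr}\xi^4+\frac{3m_{22}}4(\operatorname{tr}\xi^2)^2.$$
The classes $\psi$ and $\Gamma$ of $W$ are the images of those of $\Omega$ under the Lie algebra representation. So
$$B_W=\frac{m_2}2C_\Omega,\qquad\tau(C_W)=\frac{m_2}2\theta,\qquad\langle\Gamma_W,\Gamma_W\rangle=-\frac{m_2}2\theta_2.$$
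Now (5.1) and (5.2) give $12\,\tau(C_W^2)=\theta_2\big(5m_4+m_2+3(\rho-7)m_{22}\big)$. Both formulas follow. ∎

**Proof of (2).** The bound for $b_2$ follows from (4.1).

Let $W\subset\Lambda^2\Omega$ be the orthogonal complement of $\sigma$. It is stable of rank $(2n+1)(n-1)$, and $h:=h^1(W)=h^{2,1}=b_3/2$. Its nonzero weights are the vectors with two entries $\pm1$ and all others zero, each with multiplicity one. So $m_2=m_4=4(n-1)$ and $m_{22}=4$. By (3.3) and Lemma 5.1,
$$\big(h+(2n+1)(n-1)\big)(\rho+2n-9)\le4(n-1)^2\rho.\tag{5.4}$$

Since $b_2\ge3$, we have $\rho\ge2n+1$. So (5.4) gives
$$h\le(n-1)(2n-5)\quad(n\ge5),\qquad h\le13\quad(n=4),\qquad h\le14\quad(n=3).$$

For $n=2$ we use the following facts from [Gu]:
$$\int_X(3c_2^2-c_4)=2160,\qquad e:=\int_Xc_4=48+12b_2-3b_3,\qquad b_3\le68.$$
By (5.3), $e=432(\rho-7)/(\rho-1)$. Inequality (5.4) then becomes
$$(h+6)(216+e)\le3240.$$
Since $e\ge84-6h$, we get $(h+6)(50-h)\le540$. This fails for $7\le h\le34$, so $h\le6$.

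In all cases $b_3=2h<4n^2$. ∎

As a check, (5.4) is an equality for both known fourfolds, which have $(\rho,h)=(25,0)$ and $(9,4)$.

For $n=2$ the proof also gives $e>0$, that is, $\rho>7$. Together with $\rho\ge2n+1$, this shows
$$\rho\ge7\qquad\text{for all }n\ge2.\tag{5.5}$$

**Proof of (3).** We may assume $b_2\ge9$. By Voisin [Vo], $b_3\ne0$ implies
$$b_3\ge2^{\lfloor(b_2-1)/2\rfloor}.$$
This also follows from the Looijenga–Lunts–Verbitsky action, under which $H^3$ is a sum of spin or half-spin modules of $\mathfrak{so}(b_2)$. Hence $2^{(b_2-2)/2}<4n^2$, which is the first claim.

If $n=3$ and $b_2\ge9$, then $\rho\ge13$, and (5.4) gives $b_3\le12$. This contradicts $b_3\ge16$. ∎

## 6. Proof of Theorem A

Both sides of the inequality are additive, so we may assume that $V$ is stable, of rank $r$. A flat bundle on $X$ is trivial and has $h^1=0$. So we may also assume that
$$c_V:=\tau(C_V)/r>0.$$

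*Step 1: an identity.* Decompose orthogonally
$$\Omega^{\otimes2}\otimes\operatorname{End}V=(\epsilon\otimes\operatorname{End}V)\oplus(\epsilon^\perp\otimes1)\oplus(\epsilon^\perp\otimes\operatorname{End}_0V).$$
The first component of $\Psi$ is $-\epsilon\otimes C/2n$. The second is the $\epsilon^\perp$-part of $\frac1r\operatorname{tr}(\psi_a\psi_b)\otimes1$. Call the third $\Psi_V^\circ$. By (3.5),
$$-\tau(C^2)=\frac{\tau(C^2)}{2n}+\frac1r\Big(\tau(B^2)-\frac{\tau(C)^2}{2n}\Big)+\langle\Psi_V^\circ,\Psi_V^\circ\rangle.$$
Put $\delta(V)=-\frac{2n}r\langle\Psi_V^\circ,\Psi_V^\circ\rangle$. Rearranging, and then using (3.4), we get
$$(2n+1)\frac{\tau(C^2)}r\ =\ c_V^2-\frac{2n\,\tau(B^2)}{r^2}+\delta(V)\ \ge\ \frac{c_V^2}{2n+1}+\delta(V).\tag{6.1}$$

If $\epsilon^\perp\otimes\operatorname{End}_0V$ has no parallel sections, then $\delta(V)\ge0$ by Lemma 2.1. In general we shall prove
$$\delta(V)\ge-\eta_nc_V^2,\qquad\text{where }\eta_2=\tfrac{13}{75},\quad\eta_3=\tfrac1{42},\quad\eta_n=0\ \ (n\ge4).\tag{6.2}$$

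*Step 2: bundles associated with the frame bundle.* Let $W$ be associated with an irreducible representation of $\mathrm{Sp}(n)$. If the representation is trivial, then $\delta(W)=0$. Otherwise put
$$u=\frac{m_4\operatorname{rk}W}{m_2^2},\qquad v=\frac{m_{22}\operatorname{rk}W}{m_2^2}.$$
By Cauchy–Schwarz, $u\ge v\ge0$. The inequality $\operatorname{rk}W\cdot\sum|w|^4\ge(\sum|w|^2)^2$ gives $u+(n-1)v\ge n$.

These constraints define a convex region with vertices $(n,0)$ and $(1,1)$. Since $\rho\ge7$ by (5.5), it follows that
$$5u+3(\rho-7)v\ge\min\{5n,\ 3\rho-16\}.$$
By Lemma 5.1 and the equality in (6.1),
$$\frac{\delta(W)}{c_W^2}\ \ge\ \frac{(2n+1)\min\{5n,\,3\rho-16\}+6n}{3\rho}-1.$$

If the minimum is $3\rho-16$, the right side equals $(6n\rho-26n-16)/(3\rho)$. This is positive, because $\rho\ge7$.

If the minimum is $5n$, the upper bound in (4.1) shows that the right side is at least
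$$\frac{4n^2-10n-9}{3(2n+1)(n+3)}\ \ge\ -\eta_n.$$
This proves (6.2) for $W$.

*Step 3: arbitrary stable bundles.* Let $H\subset\mathrm{Sp}(n)\times\mathrm U(r)$ be the closure of the holonomy group of $\Omega\oplus V$. It is compact and connected, and it surjects onto $\mathrm{Sp}(n)$. Let $K$ be the kernel.

An ideal complementary to $\operatorname{Lie}K$ in $\operatorname{Lie}H$ integrates to a section $\mathrm{Sp}(n)\to H$ with normal image, because $\mathrm{Sp}(n)$ is simply connected. Thus $H=\mathrm{Sp}(n)\times K$. Accordingly
$$V=W\otimes U,$$
where $W$ and $U$ are associated with irreducible representations of $\mathrm{Sp}(n)$ and of $K$. Both are hyperholomorphic, since the curvature of the $H$-connection is $\mathrm{SU}(2)$-invariant.

We have $\psi^V=\psi^W\otimes1+1\otimes\psi^U$ and $\operatorname{tr}\psi^W=0$. Hence $c_V=c_W+c_U\ge c_W\ge0$.

Now decompose
$$\operatorname{End}_0V=(\operatorname{End}_0W\otimes1)\oplus(\operatorname{End}W\otimes\operatorname{End}_0U).$$
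The group $K$ has no invariants in $\epsilon^\perp\otimes\operatorname{End}W\otimes\operatorname{End}_0U$. So the second summand contributes a nonpositive amount to $\langle\Psi_V^\circ,\Psi_V^\circ\rangle$.

The component of $\Psi_V^\circ$ in the first summand is $(\Psi_W^\circ+Y)\otimes1$. Here $Y$ is the $\epsilon^\perp$-part of
$$\psi^W_a\ell_b+\ell_a\psi^W_b,\qquad\text{where }\ell=\frac{\operatorname{tr}\psi^U}{\operatorname{rk}U}\in H^1(\Omega).$$
The class $Y$ is the image of $R\otimes\ell$ under a parallel map. Since $H^0(S^3\Omega\otimes\Omega)=0$, it is primitive, and $\langle Y,Y\rangle\le0$.

By (3.6), the class $\langle Y,\Psi_W^\circ\rangle t^2$ is obtained from $\ell\otimes R\otimes R\otimes R$ by an $\mathrm{Sp}(n)$-invariant linear functional. By the first fundamental theorem of invariant theory, it is a linear combination of complete contractions by $\epsilon$. Each such contraction contains the factor $R_{ab}{}^c\ell_c$, which vanishes by (3.2). So $\langle Y,\Psi_W^\circ\rangle=0$.

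It follows that $\langle\Psi_V^\circ,\Psi_V^\circ\rangle\le\operatorname{rk}U\cdot\langle\Psi_W^\circ,\Psi_W^\circ\rangle$. Therefore
$$\delta(V)\ge\delta(W)\ge-\eta_nc_W^2\ge-\eta_nc_V^2,$$
which is (6.2).

*Step 4: conclusion.* By (6.1) and (6.2),
$$\tau(C^2)\ \ge\ \frac1{2n+1}\Big(\frac1{2n+1}-\eta_n\Big)\frac{\tau(C)^2}r\ >\ 0.$$
Substituting in (3.3) gives
$$1+\frac{h^1(V)}r\ \le\ \frac{2n+1}{\frac1{2n+1}-\eta_n}.$$
The right side is $187.5$ for $n=2$, $58.8$ for $n=3$, and $(2n+1)^2$ for $n\ge4$. Hence $h^1(V)\le\kappa_nr$.

For the last assertion take $V=\operatorname{End}_0E$ and use $H^1(\mathcal O)=0$. ∎

## 7. Small rank and the twistor space: proof of Theorem D

**Proof of (1).** Let $r=\operatorname{rk}E$. For $r=1$ we have $\operatorname{Ext}^1(E,E)=0$, so assume $2\le r\le n$. Suppose that $x\in H^1(\operatorname{End}E)$ is nonzero and $x^2=0$. Then $(x^\dagger)^2=0$ as well.

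The self-adjoint class $u=xx^\dagger+x^\dagger x$ has trace zero, so it is primitive. By (2.4), $\tau(u^2)=0$. Lemma 2.1 gives $u=0$. Hence $P=xx^\dagger$ satisfies
$$Px=xP=P^2=0.$$

Adjoin an odd variable $\zeta$ and put $z=P+\zeta x$. Then $z^2=0$. Since $H^1(\mathcal O)=0$, we have $\operatorname{tr}z=\lambda t$, with $\lambda=\langle x,x\rangle>0$.

A closed form representing $z$ is locally an $r\times r$ matrix over a commutative ring, namely the even part of the algebra generated by the $(0,*)$-forms and $\zeta$. It satisfies the Cayley–Hamilton identity, whose coefficients are given by Newton's formulas in the traces of its powers. In cohomology this identity reduces to
$$\frac{(\lambda t)^{r-1}}{(r-1)!}\,z=\frac{(\lambda t)^r}{r!}\cdot1.$$
The coefficient of $\zeta$ gives $t^{r-1}x=0$. Multiplying by $x^\dagger$ and taking the trace gives $\lambda t^r=0$. This contradicts $r\le n$.

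The Kuranishi map of $E$ has quadratic term $x\mapsto x^2$. So the tangent cone of the Kuranishi space is supported at the origin, and $E$ is isolated. ∎

**Proof of (2).** Write $X_s=\pi^{-1}(s)$. We use two known facts.

- For all but countably many $s$, the manifold $X_s$ has no divisors, and every stable bundle on $X_s$ is hyperholomorphic and extends to $\mathrm{Tw}(X)$. The group $\operatorname{Pic}\mathrm{Tw}(X)$ is countable. See [BT, §§2, 4].
- An irreducible bundle on $\mathrm{Tw}(X)$ that is simple on all but finitely many fibres is stable on all but finitely many fibres. This is Tomberg's theorem; see [BT, Theorem 2.12].

Let $k$ be the least positive integer such that $\mathcal E_s$ has a subsheaf of rank $k$ for uncountably many $s$.

If $k=r$, then $\mathcal E_s$ is stable, hence simple, for some $s$. Semicontinuity and Tomberg's theorem finish the proof. So suppose that $k<r$.

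*We first show that $k$ divides $r$.* Taking determinants, we find a line bundle $L$ on $\mathrm{Tw}(X)$ such that $L_s^{-1}\otimes\Lambda^k\mathcal E_s$ has a nonzero, pointwise decomposable section for uncountably many $s$.

The vector bundle $\pi_*(L^{-1}\otimes\Lambda^k\mathcal E)$ commutes with base change outside a finite set. The Plücker equations cut out a closed algebraic subset of its projectivization, and this subset dominates $\mathbb P^1$. Choose an irreducible curve in it that dominates $\mathbb P^1$. Let $\Sigma$ be its normalization, and let
$$\varphi:\mathrm{Tw}(X)\times_{\mathbb P^1}\Sigma\to\mathrm{Tw}(X)$$
be the projection.

The tautological decomposable section defines a subsheaf $\mathcal G\subset\varphi^*\mathcal E$ of rank $k$. Away from the branch locus, the image of the trace map $\varphi_*\mathcal G\to\mathcal E$ is the sum of the local branches of $\mathcal G$. This image is nonzero, so it has rank $r$ by irreducibility.

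Thus, for all but countably many $s$, the bundle $\mathcal E_s$ is generically spanned by finitely many saturated subsheaves $G_i$ of rank $k$, and it has no nonzero subsheaf of smaller rank. Choose a maximal subfamily whose sum is direct. Every other $G_i$ meets this sum in a nonzero subsheaf, which must have rank $k$. So the direct sum has rank $r$.

The $G_i$ are reflexive. On a manifold without divisors, an injection between reflexive sheaves of equal rank is an isomorphism. Hence, for all but countably many $s$, the bundle $\mathcal E_s$ is a direct sum of stable hyperholomorphic bundles of rank $k$. In particular, $k$ divides $r$.

*We now derive a contradiction.* By hypothesis, $k\le n$. By (1), the moduli spaces of stable hyperholomorphic bundles of rank $k$ on $X$ are discrete. They are second countable, and there are countably many topological types. By uniqueness of Hermite–Einstein connections, there are only countably many irreducible hyperholomorphic connections of rank $k$, up to isomorphism.

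So one of them, with extension $\mathcal V$ to $\mathrm{Tw}(X)$, satisfies $\operatorname{Hom}(\mathcal V_s,\mathcal E_s)\ne0$ for uncountably many $s$. Then $\pi_*(\mathcal V^*\otimes\mathcal E)\ne0$. For large $m$ we obtain a nonzero map
$$\mathcal V\otimes\pi^*\mathcal O(-m)\to\mathcal E.$$
Its image has rank at most $k<r$. This contradicts the irreducibility of $\mathcal E$. ∎
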